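\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[round]{natbib}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator*{\ave}{ave}

\begin{document}
\title{How Many Regressors Can a Dynamic Panel Support?\\ Uniform Inference without Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study fixed effects panels with $N$ units, a fixed number $T$ of periods and $p$ predetermined regressors, where $p$ may be proportional to $N$. Nothing is assumed to be sparse, and neither the feedback from outcomes to regressors nor the heteroskedasticity is modelled. We construct a polynomial time estimator that is $\sqrt N$-consistent and asymptotically gaussian, uniformly over the model, as long as an effective number of regressors stays below a fraction of $N$ less than one. It yields honest confidence intervals of length of order $N^{-1/2}$. We then show that the condition is sharp. Near a gaussian design whose regressors share one autocorrelation matrix, $\sqrt N$-consistent estimation of a coefficient is possible if and only if $\lim p/N$ is less than the sum of the first stage $R^2$'s of the $T-1$ transformed equations. For serially uncorrelated regressors this sum is $T-H_T$, where $H_T=1+1/2+\dots+1/T$, and the local minimax risk with unit error variance is asymptotically $1/(NT-NH_T-p)$. When feedback is possible, a fixed effect thus costs $H_T$ degrees of freedom instead of one.
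\end{abstract}

\section{Introduction}

Economists turn to panel data in order to separate dynamic responses from permanent differences between workers, firms or regions. The basic model for this purpose is
\begin{equation}\label{dgp}
y_{i,t}=z_{i,t}'\alpha+\eta_i+\varepsilon_{i,t},\qquad i=1,\dots,N,\quad t=1,\dots,T,
\end{equation}
where $\eta_i$ is a fixed effect. The $p\times1$ vector $z_{i,t}$ is predetermined: it may contain lags of $y_{i,t}$ and other variables that respond to past shocks. Credible specifications often call for many controls. This paper asks how many can be included if one wants valid inference on a coefficient of interest.

\cite{KT} opened the study of inference in (\ref{dgp}) with large $p$. They obtain honest confidence intervals from a desparsified Lasso when $\alpha$ is sparse and the fixed effects and the inverse second moment matrix of the regressors are weakly sparse. Other procedures for dynamic panels are due to \cite{CK}, \cite{SGCT} and \cite{CFHW}. These also rely on sparsity, which is an assumption about the unknown coefficients that economic theory seldom supplies.

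With strictly exogenous regressors one can do without it. The within estimator is unbiased whenever it is defined, the relevant count of degrees of freedom is $NT-N-p$, and robust standard errors are available with $p$ proportional to the sample size \citep{CJN,KSS}. Feedback changes the picture. The fixed effects produce the bias of \cite{Nickell}, and \cite{MS} show that many ordinary regressors can also make least squares inconsistent. Their correction allows proportionally many regressors, but its theory is for i.i.d.\ errors and linear feedback with constant coefficients. \cite{MSJ} allow general exclusion restrictions within clusters, with the many controls kept strictly exogenous. The many instruments literature following \cite{Bekker} keeps the number of endogenous regressors small. We know of no valid procedure for proportionally many predetermined regressors with feedback of unknown form, and of no result on where the limit lies.

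We provide both. Our first contribution is an estimator that is $\sqrt N$-consistent and uniformly asymptotically gaussian for any fixed $T\geq2$. It uses only the sequential moment conditions of \cite{AB} and \cite{ABo}, bounded moments, an identification condition, and the requirement that an effective dimension $d\asymp p$ satisfy $\limsup d/N<1$. A jackknife turns it into honest confidence intervals. If $p=o(N)$, the estimator has the variance given by the fixed $p$ formula and the intervals have exact asymptotic coverage.

Our second contribution is a matching impossibility theorem. In a gaussian submodel the condition $d<N$ reads $p<\tau N$, where $\tau$ is a sum of first stage $R^2$'s. If $\lim p/N\geq\tau$, no estimator is $\sqrt N$-consistent. This is so although $\alpha$ is strongly identified and the within estimator may have many degrees of freedom to spare. For serially uncorrelated regressors $\tau=T-H_T$. Two periods then support $N/2$ regressors rather than $N$, and three periods support $7N/6$ rather than $2N$. Below this threshold we find the exact local minimax risk, $1/(NT-NH_T-p)$, and our estimator attains it.

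The estimator expands an inverse moment matrix in a power series and estimates each term by a $U$-statistic. This idea underlies the higher order influence functions of \cite{RLTV} and \cite{LMNR}, and the estimators of \cite{KV} and \cite{CLM}. Reaching a sharp threshold with self-avoiding walks of logarithmic length, computed by the colour coding of \cite{AYZ}, is familiar from community detection; see \cite{HS}. What is needed here is a variance bound with the exact growth rate for matrices whose entries depend on each other in an arbitrary way. Our lower bound is unrelated in construction to those of \cite{KDLMW} for adaptively collected data, since it uses i.i.d.\ gaussian units. Minimax theory for dense regression with exogenous regressors and more regressors than observations is developed by \cite{Lu}.

Section \ref{model} presents the assumptions, the estimator and a risk bound. Section \ref{inference} derives the limiting distribution and Section \ref{honest} the confidence intervals. Section \ref{threshold} establishes the threshold and the efficiency bound, and Section \ref{conclusion} concludes. Proofs are in Appendix A, while Appendix B states a result on random matrices used there.

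\section{The Model}\label{model}

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix, $\|\cdot\|_F$ for the Frobenius norm of a matrix or tensor, and $\|\cdot\|_{L^q}$ for the $L^q$ norm of a random variable. The $j$th unit vector is $e_j$, $\iota$ is the $T\times1$ vector of ones, and $\Phi$ is the standard normal distribution function. An equally weighted average is denoted by $\ave$. Limits are taken as $N\to\infty$ with $T\geq2$ fixed. The dimension $p$ and the law of the data may change with $N$, but the constants $c,C>0$ do not.

Let $Z_i$ be the $T\times p$ matrix with rows $z_{i,t}'$, so that $y_i=Z_i\alpha+\eta_i\iota+\varepsilon_i$.

\subsection{Moment Conditions and Assumptions}

Let $\mathcal W$ be the space of lower triangular $T\times T$ matrices $W$ with $\iota'W=0$. Fix $W\in\mathcal W$ and put
\[
G_i=Z_i'W'Z_i,\qquad g_i=Z_i'W'y_i,\qquad \xi_i=Z_i'W'\varepsilon_i=\sum_{s\leq t}W_{ts}z_{i,s}\varepsilon_{i,t}.
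\]
Then $g_i=G_i\alpha+\xi_i$ is free of $\eta_i$. Write $\Gamma=\E G_i$, $X_i=G_i-\Gamma$ and $\Omega=\E\xi_i\xi_i'$.

\begin{assumption}\label{A1}
The triples $(Z_i,\eta_i,\varepsilon_i)$ are i.i.d., and $\E[z_{i,s}\varepsilon_{i,t}]=0$ for $s\leq t$.
\end{assumption}

Assumption \ref{A1} gives $\E\xi_i=0$. It does not restrict the dependence between $\eta_i$ and the regressors. Regressors may respond to all earlier shocks, nonlinearly and differently for different units, and the errors may be conditionally heteroskedastic.

\begin{assumption}\label{A2}
For every $q\geq2$ there is a constant $C_q$ such that $\|a'z_{i,t}\|_{L^q}\leq C_q\|a\|$ and $\|\varepsilon_{i,t}\|_{L^q}\leq C_q$ for all $a\in\R^p$ and all $t$. Moreover, $\|\alpha\|\leq N$.
\end{assumption}

The moment condition holds for subgaussian or subexponential vectors. It requires neither independent coordinates nor concentration of quadratic forms. The bound on $\|\alpha\|$ could be any power of $N$, at the price of a larger constant in (\ref{tuning}) below.

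\begin{assumption}\label{A3}
There are constants $\lambda>0$ and $\theta\in(0,1)$ such that
\begin{enumerate}[(a)]
\item $a'\Gamma a\geq\lambda\|a\|^2$ for all $a\in\R^p$;
\item $d:=\lambda^{-2}\max\{\|\E G_iG_i'\|,\|\E G_i'G_i\|\}\leq\theta N$.
\end{enumerate}
\end{assumption}

Part (a) is the identification condition. To interpret it, let $W$ be the forward demeaning matrix, whose $s$th column is $e_s-(e_s+\dots+e_T)/(T-s+1)$. If $\E z_{i,t}z_{i,t}'$ does not depend on $t$, then
\[
a'\Gamma a=\sum_{s<t}\frac{\E(a'z_{i,s}-a'z_{i,t})^2}{2(T-s+1)} ,
\]
so (a) only asks that every linear combination of the regressors vary within units.

We call $d$ the effective number of regressors. Assumption \ref{A2} gives $d\leq Cp$. Since $G_i$ has rank at most $T$, we also have $\E\|G_i\|_F^2\geq(\tr\Gamma)^2/T\geq\lambda^2p^2/T$. Hence
\begin{equation}\label{dp}
p/T\leq d\leq Cp .
\end{equation}
Part (b) therefore allows $p$ to be proportional to $N$. Section \ref{threshold} shows that $\theta<1$ cannot be relaxed.

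\subsection{The Estimator}

A formal expansion of the instrumental variables estimator $(\sum_iG_i)^{-1}\sum_ig_i$ around $\alpha$ consists of products
\[
\Gamma^{-1}X_{i_1}\Gamma^{-1}X_{i_2}\cdots\Gamma^{-1}\xi_{i_k}.
\]
Such a product has mean zero if its indices are distinct. Repeated indices produce a bias, the first term of which is $-N^{-1}\Gamma^{-1}\E[G_i\Gamma^{-1}\xi_i]$ and can be of order $p/N$. We therefore solve the moment equations by an iteration that never uses a unit twice, and average over all orders in which the units can be used.

Choose $\zeta\in(0,1/2)$ such that $r:=\sqrt\theta/(1-\zeta)^2<1$. Let $\bar\Gamma$ be a constant upper bound for $\|\Gamma\|$, which exists by Assumption \ref{A2}, and set
\begin{equation}\label{tuning}
\gamma=\frac{2\zeta\lambda}{\bar\Gamma^2},\qquad \rho=1-\gamma\lambda(1-\zeta),\qquad K=\Big\lceil\frac{2\log N}{(1-r)(1-\rho)}\Big\rceil,\qquad J=\lceil K/\zeta\rceil .
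\end{equation}
Divide the units into $J$ groups of size $\lfloor N/J\rfloor$ and discard the remainder. Let $\bar G_j$ and $\bar g_j$ be the means of $G_i$ and $g_i$ in group $j$. For a sequence $(j_1,\dots,j_K)$ of distinct groups, compute
\begin{equation}\label{iter}
a_0=0,\qquad a_l=a_{l-1}+\gamma(\bar g_{j_l}-\bar G_{j_l}a_{l-1}),\quad l=1,\dots,K .
\end{equation}
The estimator $\tilde\alpha$ is the average of $a_K$ over all such sequences.

There is no need to enumerate the sequences. For sets $S$ of groups, define $a(\emptyset)=0$ and
\[
a(S)=\ave_{j\in S}\big[a(S\setminus j)+\gamma\{\bar g_j-\bar G_ja(S\setminus j)\}\big].
\]
Then $\tilde\alpha=\ave_{|S|=K}a(S)$. There are at most $2^J=N^{O(1)}$ sets, so $\tilde\alpha$ is computable in polynomial time. The degree of the polynomial is large when $\theta$ is close to one.

\subsection{The Risk Bound}

\begin{thm}[Risk bound]\label{T1}
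Uniformly over the laws satisfying Assumptions \ref{A1}--\ref{A3} with given constants, and over $b\in\R^p$ with $\|b\|=1$,
\[
\E\big[b'(\tilde\alpha-\alpha)\big]^2\leq\frac{\|\Omega\|}{\lambda^2}\cdot\frac{1+d/N}{N-d}+o(1/N).
\]
\end{thm}

Theorem \ref{T1} uses Assumption \ref{A2} only with $q=4$. The bound does not involve $\alpha$ or the fixed effects, and $N-d$ plays the role of the degrees of freedom. Every single coefficient is estimated at the parametric rate, even when $p$ is too large for the whole vector to be estimated consistently.

\section{Inference}\label{inference}

\subsection{Expansion and Variance Estimator}

Let $\mathcal I_k$ be the set of ordered $k$-tuples of units from $k$ different groups, and let $M=I_p-\gamma\Gamma$. In (\ref{iter}) the error $a_l-\alpha$ starts at $-\alpha$. At each step it is multiplied by $M-\gamma\bar X_{j_l}$ and then increased by $\gamma\bar\xi_{j_l}$, where bars denote group means. Multiplying out and averaging gives
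\begin{align}
\tilde\alpha-\alpha&=\Delta+\sum_{k=1}^KU_k,\qquad \Delta=-\ave_{j_1,\dots,j_K}(M-\gamma\bar X_{j_K})\cdots(M-\gamma\bar X_{j_1})\alpha,\label{exp}\\
U_k&=(-1)^{k-1}\gamma^k\sum_{m_1+\dots+m_k\leq K-k}\ \ave_{\mathcal I_k}\ M^{m_1}X_{i_1}M^{m_2}X_{i_2}\cdots X_{i_{k-1}}M^{m_k}\xi_{i_k},\label{Uk}
\end{align}
where the $m_l$ are nonnegative integers. The term $\Delta$ turns out to be negligible. The $U_k$ have mean zero and are uncorrelated. When $p\asymp N$, each of them can contribute to the limiting distribution.

Let $\tilde\alpha^{(j)}$ be the average of $a(S)$ over the sets of size $K$ that omit group $j$. These are by-products of the computation of $\tilde\alpha$. For a unit vector $b$ define
\[
\hat V=\sum_{j=1}^J\big[b'(\tilde\alpha^{(j)}-\tilde\alpha)\big]^2,\qquad V=\sum_{k=1}^K\E(b'U_k)^2,\qquad V^+=\sum_{k=1}^Kk\,\E(b'U_k)^2 .
\]

\subsection{The Asymptotic Distribution of $\tilde\alpha$}

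\begin{assumption}\label{A4}
The smallest eigenvalue of $\Omega$ is bounded away from zero.
\end{assumption}

Let $\mathcal P_N$ be the set of laws satisfying Assumptions \ref{A1}--\ref{A4} with given constants.

\begin{thm}\label{T2}
Uniformly over $\mathcal P_N$ and unit vectors $b$, we have $c/N\leq V\leq V^+\leq C/N$ for large $N$, and
\[
\sup_{x\in\R}\Big|\PP\Big(\frac{b'(\tilde\alpha-\alpha)}{\sqrt V}\leq x\Big)-\Phi(x)\Big|\to0,\qquad \frac{\hat V}{V^+}\xrightarrow{p}1 .
\]
If $p=o(N)$, then both $NV$ and $NV^+$ equal $b'\Gamma^{-1}\Omega(\Gamma^{-1})'b+o(1)$.
\end{thm}

For $p=o(N)$ the regressors cost nothing to first order, since the variance is the usual sandwich formula. For $p\asymp N$ the variance is larger. The jackknife then overstates it by a bounded factor, as one expects from \cite{ES}.

\section{Honest Confidence Intervals}\label{honest}

For a level $\beta\in(0,1)$ let
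\[
CI=\Big[b'\tilde\alpha-\Phi^{-1}(1-\beta/2)\sqrt{\hat V},\ b'\tilde\alpha+\Phi^{-1}(1-\beta/2)\sqrt{\hat V}\Big].
\]

\begin{thm}\label{T3}
We have
\[
\liminf_{N\to\infty}\ \inf_{\mathcal P_N}\ \inf_{\|b\|=1}\PP(b'\alpha\in CI)\geq1-\beta ,
\]
and the length of $CI$ is $O_p(N^{-1/2})$ uniformly over $\mathcal P_N$ and $b$. If $p=o(N)$, the coverage probability converges uniformly to $1-\beta$.
\end{thm}

One sample size thus secures approximately correct coverage for all coefficients, fixed effects and feedback mechanisms in the model. The intervals need no preliminary estimate of $\alpha$, of the residuals or of the feedback.

\section{The Largest Number of Regressors}\label{threshold}

We now show that no procedure can accommodate more regressors. Fix a positive definite $T\times T$ correlation matrix $R$. Write $Z_i=R^{1/2}\tilde Z_i$ and stack the rows $\tilde z_{i,t}$ of $\tilde Z_i$ in $\tilde z_i\in\R^{Tp}$. For $\delta\in(0,1)$, let $\mathcal G_N(R,\delta)$ be the set of laws satisfying Assumption \ref{A1} such that
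\begin{enumerate}[(i)]
\item $(\tilde z_i',\eta_i,\varepsilon_i')'$ is centred gaussian, with covariance matrix within $\delta$ of the identity in operator norm;
\item $(\eta_i,\varepsilon_i')'\sim N(0,I_{T+1})$ and $\|\alpha\|\leq\delta$.
\end{enumerate}
At the centre of this class the regressors are mutually independent and each has autocorrelation matrix $R$. Throughout the class, $\varepsilon_{i,t}$ is independent of the fixed effect, past outcomes, and current and past regressors jointly.

Equip the $T\times T$ matrices with the trace inner product. Let $B$ be the orthogonal projection of $I_T$ on $R^{1/2}\mathcal WR^{1/2}$, and define
\[
\tau=\|B\|_F^2=\tr B,\qquad W_R=R^{-1/2}BR^{-1/2}\in\mathcal W .
\]

The number $\tau$ has a simple meaning. Let $f_t$, $t<T$, be the $t$th column of the forward demeaning matrix, so that $\mathcal W$ is spanned by the $f_te_s'$ with $s\leq t$. Orthonormalize the vectors $R^{1/2}f_t$ backwards in $t$ and the vectors $R^{1/2}e_s$ forwards in $s$. Their outer products with $s\leq t$ form an orthonormal basis of $R^{1/2}\mathcal WR^{1/2}$, which gives
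\[
\tau=\mathsf R_1^2+\dots+\mathsf R_{T-1}^2 .
\]
Here $\mathsf R_t^2$ is the population $R^2$ from regressing the period $t$ forward deviation of a regressor, purged of its later forward deviations, on its levels up to period $t$. If $T=2$ and the correlation between periods is $\varrho$, then $\tau=(1-\varrho)/2$. If $R=I_T$, then $W_R$ is the forward demeaning matrix, $\mathsf R_t^2=(T-t)/(T-t+1)$ and $\tau=T-H_T$. In all cases $\tau>0$, because $\tr(W'R)=1-R_{12}>0$ for $W=(e_1-e_2)e_1'$.

\begin{thm}\label{T4}
Let $p/N\to\kappa\in(0,\infty)$. Infima below are over all estimators of $\alpha_1$.
\begin{enumerate}[(a)]
\item If $\kappa<\tau$ and $\delta$ is small enough, then for large $N$ the laws in $\mathcal G_N(R,\delta)$ satisfy Assumptions \ref{A1}--\ref{A4} with $W=W_R$ and fixed constants. Thus Theorems \ref{T1}--\ref{T3} apply.
\item If $\kappa\geq\tau$, then for every $\delta$ and every $x>0$,
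\[
\lim_{N\to\infty}\ \inf_{\hat\alpha_1}\ \sup_{\mathcal G_N(R,\delta)}\PP\big(\sqrt N|\hat\alpha_1-\alpha_1|>x\big)=1 .
\]
\item If $R=I_T$ and $\kappa<T-H_T$, then for every $\delta$,
\[
\liminf_{N\to\infty}\ \inf_{\hat\alpha_1}\ \sup_{\mathcal G_N(I_T,\delta)}N\,\E(\hat\alpha_1-\alpha_1)^2\geq\frac1{T-H_T-\kappa},
\]
while the estimator of part (a) satisfies
\[
\lim_{\delta\to0}\ \limsup_{N\to\infty}\ \sup_{\mathcal G_N(I_T,\delta)}N\,\E(\tilde\alpha_1-\alpha_1)^2=\frac1{T-H_T-\kappa}.
\]
\end{enumerate}
\end{thm}

Part (b) rules out honest intervals whose length is uniformly $O_p(N^{-1/2})$, as one sees by taking the midpoint as an estimator. It applies to every larger model, and to estimators that exploit normality, homoskedasticity and all available moment conditions. The failure is not one of identification, since $\Gamma$ is within $O(\delta)$ of $\tau I_p$ on the whole class. It arises because small unknown correlations among the regressors can conceal a change in $\alpha_1$.

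Part (c) gives the exact price of allowing for feedback. At the centre of the class, the within estimator has variance $1/(NT-N-p-1)$, but its validity rests on strict exogeneity. Without strict exogeneity the best risk that can be guaranteed is asymptotically $1/(NT-NH_T-p)$.

\section{Conclusion}\label{conclusion}

Uniform inference in a short dynamic panel is possible without sparsity and without a model of the feedback, even if the number of regressors is proportional to the sample size. In the gaussian benchmark the admissible number is $N$ times the sum of the first stage $R^2$'s. Our estimator reaches this limit, and it is locally minimax when the regressors are serially uncorrelated.

Several questions remain. We have kept $T$ fixed, and we do not claim that $d<N$ is necessary for every design. In particular, $d$ depends on the weakest direction of $\Gamma$, and a less demanding condition may suffice when only a few directions are weak. The intervals are conservative when $p\asymp N$. Finally, our results are asymptotic, and routine use near the threshold would call for a faster algorithm.

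\section{Appendix A}

All uniform statements are proved along an arbitrary sequence of laws and unit vectors $b$. By (\ref{dp}) and Assumption \ref{A3}, $p\leq TN$ in the proofs of Theorems \ref{T1}--\ref{T3}.

\subsection{Chains and Diagrams}

Let $Y_i=(X_i,\xi_i)$, a centred $p\times(p+1)$ matrix. A \emph{chain} of length $k$ is a function
\[
f(i_1,\dots,i_k)=a'Y_{i_1}A_1Y_{i_2}\cdots A_{k-1}Y_{i_k}a^*,
\]
where the vectors $a,a^*$ and the $(p+1)\times p$ matrices $A_l$ are nonrandom and have norm at most one. We require the last row of each $A_l$ to be zero, so that $\xi_i$ can enter only in the last position. Put $\bar f=\ave_{\mathcal I_k}f$.

A \emph{diagram} on $q$ chains is a partition of all their positions into classes, called vertices. Each vertex contains at least two positions and at most one from each chain. The \emph{value} of the diagram is the expectation of the product of the chains when each vertex carries its own unit. Only index patterns of this kind contribute to moments of the $\bar f$, because the $Y_i$ are independent and centred.

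The value is a contraction of tensors. A vertex with $n$ positions carries $\E Y_i^{\otimes n}$, which has $2n$ indices, or \emph{legs}. We \emph{cap} a leg by contracting it with a vector of norm at most one. The $2q$ legs at the ends of the chains are capped. The other legs are joined in pairs by \emph{edges}, which carry the matrices $A_l$. No edge joins a vertex to itself.

\begin{lemma}\label{L1}
Fix $n\geq2$. If $j$ legs of $\E Y_i^{\otimes n}$ are capped, the resulting tensor has Frobenius norm at most $CN^{n/2-j/4}$.
\end{lemma}

\begin{proof}
With $x_{i,t}=(z_{i,t}',\varepsilon_{i,t})'$ we have $Y_i=\sum_{s,t}W_{ts}(z_{i,s}x_{i,t}'-\E z_{i,s}x_{i,t}')$. Hence $\E Y_i^{\otimes n}$ is a fixed linear combination of tensors $\E[u_1\otimes\dots\otimes u_{2n}]$, where each $u_l$ is some $z_{i,s}$ or $x_{i,t}$ of unit $i$ or of an independent copy. Let $(\check u_l)$ be an independent copy of $(u_l)$, and let $a_l$ be the caps. The squared Frobenius norm of the capped tensor is
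\[
\E\prod_{l\text{ capped}}(a_l'u_l)(a_l'\check u_l)\prod_{l\text{ not capped}}u_l'\check u_l .
\]
By independence and Assumption \ref{A2},
\[
\|(a_l'u_l)(a_l'\check u_l)\|_{L^{2n}}\leq C,\qquad \|u_l'\check u_l\|_{L^{2n}}\leq C\big\|\,\|\check u_l\|\,\big\|_{L^{2n}}\leq C\sqrt N .
\]
H\"older's inequality bounds the squared norm by $CN^{(2n-j)/2}$.
\end{proof}

\begin{lemma}\label{L2}
Consider a diagram on $q$ chains of fixed lengths with total length $\ell$. Suppose it contains $\mu$ disjoint pairs of vertices, each pair joined by exactly one edge. Then its value is at most $CN^{\ell/2-q/2-\mu/4}$ in absolute value.
\end{lemma}

\begin{proof}
Contracting two tensors along all the edges between them amounts to a matrix product $P'AQ$. Here $P$ and $Q$ are the tensors with the contracted legs as row index, and $\|A\|\leq1$. We have
\begin{equation}\label{CS}
\|P'AQ\|_F\leq\|A\|\,\|P\|\,\|Q\|_F\leq\|A\|\,\|P\|_F\|Q\|_F .
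\end{equation}
If there is exactly one edge, $\|P\|$ is the supremum of the Frobenius norms obtained by capping that leg. Apply the $2q$ caps. Merge the $\mu$ pairs using the first inequality in (\ref{CS}), and then merge the remaining tensors two at a time using the second. By Lemma \ref{L1}, the result is at most $CN^{\ell/2-(2q+\mu)/4}$.
\end{proof}

The next lemma is the key step. It lets the length grow while keeping the exact rate of growth. Put $\sigma^2=\theta\lambda^2N$, and note that $\|\E X_iX_i'\|$ and $\|\E X_i'X_i\|$ are at most $\lambda^2d\leq\sigma^2$. For a permutation $\pi$ of $\{1,\dots,k\}$ let
\[
\val(\pi)=\E f(1,\dots,k)f(\pi(1),\dots,\pi(k)).
\]

\begin{lemma}\label{L3}
For large $N$ and every chain of length $k\leq K$,
\begin{equation}\label{perm}
\E\bar f^2=|\mathcal I_k|^{-1}\sum_\pi\val(\pi),\qquad \sum_\pi|\val(\pi)|\leq C\sigma^{2(k-1)} .
\end{equation}
The permutations other than the identity and the reversal contribute at most $CkN^{-1/8}\sigma^{2(k-1)}$ to the last sum. Moreover,
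\begin{equation}\label{chain}
\gamma^k\|\bar f\|_{L^2}\leq CN^{-1/2}\{r(1-\rho)\}^k ,
\end{equation}
also when one group is deleted. The constants do not depend on $k$.
\end{lemma}

\begin{proof}
Terms with different sets of units are uncorrelated, and $\mathcal I_k$ is closed under permutations. This gives the identity in (\ref{perm}).

Fix $\pi$ and number the vertices $1,\dots,k$ along the first chain. Cut this sequence between $l$ and $l+1$ whenever these vertices are not neighbours in the second chain. This leaves $s$ \emph{strips}. Each strip appears in the second chain as a block, forwards or backwards. The number of permutations with $s$ strips is therefore at most
\[
\binom{k-1}{s-1}s!\,2^s\leq2s(2k)^{s-1}.
\]
Only the identity and the reversal have $s=1$.

Consider a vertex in the interior of a strip. It maps the two legs on one side to the two legs on the other by $Q\mapsto\E[X^{(1)}QX^{(2)}]$, where each $X^{(j)}$ is $X_i$ or $X_i'$. By the Cauchy--Schwarz inequality,
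\[
|\E\tr(P'X^{(1)}QX^{(2)})|\leq\big(\E\|P'X^{(1)}\|_F^2\,\E\|QX^{(2)}\|_F^2\big)^{1/2}\leq\sigma^2\|P\|_F\|Q\|_F .
\]
Thus the $n$ interior vertices of a strip act as an operator of norm at most $\sigma^{2n}$ on the double edge between its two end vertices.

There remain $e\leq2s$ end vertices, and they carry all four caps. At each of the $s-1$ cuts, two end vertices are joined by exactly one edge. Taking every other cut gives at least $(s-1)/2$ disjoint pairs. Merge as in Lemma \ref{L2}, with the operators just described included in the matrix $A$ of (\ref{CS}). Since $\sigma^2\asymp N$, this gives
\[
|\val(\pi)|\leq\sigma^{2(k-e)}(CN)^eN^{-1-(s-1)/8}\leq C^{s}\sigma^{2(k-1)}N^{-(s-1)/8}.
\]
Summing over $s$, with $k\leq K=O(\log N)$, proves both bounds on the sum.

Finally, with or without one deleted group,
\[
|\mathcal I_k|\geq\{(J-K)\lfloor N/J\rfloor\}^k\geq\{(1-\zeta)^2N\}^k
\]
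for large $N$. Hence $\|\bar f\|_{L^2}\leq CN^{-1/2}\{\lambda\sqrt\theta/(1-\zeta)\}^k$. This is (\ref{chain}), because $\gamma\lambda\sqrt\theta/(1-\zeta)=r(1-\rho)$.
\end{proof}

\begin{lemma}\label{L4}
For $q$ chains of fixed lengths, each diagram contributes $O(N^{-q/2})$ to $\E\bar f_1\cdots\bar f_q$. The contribution is $o(N^{-q/2})$ unless every connected component of the diagram consists of exactly two chains.
\end{lemma}

\begin{proof}
Let the diagram have $v$ vertices and total length $\ell$. All but a fraction $O(1/J)$ of the assignments of units to vertices use $v$ different groups. The contribution is therefore $(1+o(1))N^{v-\ell}$ times the value. By Lemma \ref{L2} it is $O(N^{v-\ell/2-q/2-\mu/4})$. Now $v\leq\ell/2$, with equality only if every vertex has two positions.

Suppose that equality holds, so that at each of its vertices a chain meets one partner chain. If every chain has the same partner at all of its vertices, then all components consist of two chains. Otherwise some chain has different partners at two consecutive vertices. These vertices are joined by exactly one edge, so we may take $\mu=1$.
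\end{proof}

\subsection{Proof of Theorem \ref{T1}}

By Assumption \ref{A3}(a) and (\ref{tuning}), $\|M\|^2\leq1-2\gamma\lambda+\gamma^2\bar\Gamma^2\leq\rho^2$. After multiplication by $b'$, each average in (\ref{Uk}) is $\rho^{m_1+\dots+m_k}$ times the average of a chain. Thus (\ref{chain}) gives
\begin{equation}\label{tail}
\|b'U_k\|_{L^2}\leq CN^{-1/2}r^k,\qquad k\leq K .
\end{equation}
Expanding the product that defines $\Delta$ in the same way,
\begin{equation}\label{Delta}
\|b'\Delta\|_{L^2}\leq C\|\alpha\|\sum_{k=0}^K\binom Kk\rho^{K-k}\{r(1-\rho)\}^k\leq CNe^{-(1-r)(1-\rho)K}\leq C/N .
\end{equation}
Now fix $k$. Since $\gamma\sum_{m\geq0}M^m=\Gamma^{-1}$ and $K\to\infty$, the bound (\ref{chain}) also shows that
\begin{equation}\label{Sk}
\|b'U_k-S_k\|_{L^2}=o(N^{-1/2}),\qquad S_k=(-1)^{k-1}\ave_{\mathcal I_k}b'\Gamma^{-1}X_{i_1}\cdots\Gamma^{-1}X_{i_{k-1}}\Gamma^{-1}\xi_{i_k}.
\end{equation}
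As $\|\Gamma^{-1}\|\leq1/\lambda$, the variable $\lambda^kS_k$ is the average of a chain. Taking expectations one unit at a time from the right, we find for this chain
\begin{equation}\label{id}
\val(\mathrm{id})\leq\|\Omega\|(\lambda^2d)^{k-1}.
\end{equation}
By the Cauchy--Schwarz inequality the reversal obeys the same bound. It differs from the identity only if $k\geq2$. Lemma \ref{L3} now yields
\begin{equation}\label{Vk}
N\E S_k^2\leq(1+1\{k\geq2\})\|\Omega\|\lambda^{-2}(d/N)^{k-1}+o(1).
\end{equation}
Sum over $k$, using (\ref{tail}) for the tail of the sum and (\ref{Delta}) for the remainder in (\ref{exp}). This proves the theorem. \qed

\subsection{Proof of Theorem \ref{T2}}

We have $N\E S_1^2=b'\Gamma^{-1}\Omega(\Gamma^{-1})'b+o(1)$, which is bounded away from zero by Assumption \ref{A4}. Together with (\ref{tail}) and (\ref{Sk}), this gives the bounds on $V$ and $V^+$. If $p=o(N)$, then $d=o(N)$, and the last claim follows from (\ref{tail}) and (\ref{Vk}).

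\subsubsection*{Asymptotic normality}

Fix $k_0$ and put $F=S_1+\dots+S_{k_0}$. By Lemma \ref{L4}, up to $o(N^{-q/2})$ the moment $\E F^q$ is a sum over diagrams that split the $q$ chains into pairs. The value of such a diagram is the product of the values of its components. Its weight $(1+o(1))N^{v-\ell}$ factors in the same way. Hence
\[
\E F^q=1\{q\text{ even}\}(q-1)!!\,(\E F^2)^{q/2}+o(N^{-q/2}).
\]
By the method of moments, $F/\|F\|_{L^2}$ converges in distribution to $N(0,1)$. By (\ref{tail})--(\ref{Sk}),
\[
\sq{}rt N\,\|b'(\tilde\alpha-\alpha)-F\|_{L^2}\leq Cr^{k_0}+o(1),\qquad N|V-\E F^2|\leq Cr^{2k_0}+o(1).
\]
Letting $k_0\to\infty$ proves the convergence in distribution. It is uniform in $x$ because $\Phi$ is continuous.

\subsubsection*{The jackknife}

Let $D_{jk}$ be the part of $b'U_k$ that comes from tuples containing a unit of group $j$. Deleting a group multiplies $|\mathcal I_k|$ by $(J-k)/J$. Hence, with $\Delta^{(j)}$ the counterpart of $\Delta$,
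\[
b'(\tilde\alpha^{(j)}-\tilde\alpha)=b'(\Delta^{(j)}-\Delta)+\sum_{k=1}^K\frac{k\,b'U_k-JD_{jk}}{J-k}.
\]
Regard both sides as vectors indexed by $j$, with the norm $(\E\sum_j(\cdot)^2)^{1/2}$. The first term has norm $O(\sqrt J/N)$ by (\ref{Delta}). The terms $k\,b'U_k/(J-k)$ have total norm $O((JN)^{-1/2})$ by (\ref{tail}). Each tuple meets exactly $k$ groups, so orthogonality gives $\E\sum_jD_{jk}^2=k\E(b'U_k)^2$. It follows that the vector is within
\[
N^{-1/2}\Big(C\sum_{k>k_0}kr^k+o(1)\Big)
\]
of $(-D_j)_{j\leq J}$, where $D_j$ is the part of $F$ that involves group $j$.

We have $\E\sum_jD_j^2=\sum_{k\leq k_0}k\E S_k^2$. It remains to show that $\sum_jD_j^2$ has variance $o(N^{-2})$. Its second moment is the expansion of $\E F^4$ with each term multiplied by $n_{12}n_{34}$, where $n_{ab}\leq k_0$ is the number of groups shared by tuples $a$ and $b$. In any diagram, $n_{ab}$ equals the number of shared vertices except for a fraction $O(1/J)$ of the assignments. The exceptions contribute $o(N^{-2})$ by Lemma \ref{L4}.

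We may therefore assume that chains 1 and 2 share a vertex, and likewise chains 3 and 4. By Lemma \ref{L4}, only diagrams with components $\{1,2\}$ and $\{3,4\}$ then matter. Their sum is $(\E\sum_jD_j^2)^2+o(N^{-2})$. Letting $k_0\to\infty$ gives $\hat V=V^++o_p(1/N)$. \qed

\subsection{Proof of Theorem \ref{T3}}

By Theorem \ref{T2}, for any $\epsilon>0$ we have $(1-\epsilon)V\leq\hat V\leq2C/N$ with probability tending to one uniformly. The claims on coverage and length follow from this and the uniform normal approximation. If $p=o(N)$, then $\hat V/V\to1$ in probability, so the limiting coverage is exact. \qed

\subsection{Proof of Theorem \ref{T4}}

\subsubsection*{Part (a) and the upper bound in part (c)}

With $W=W_R$ we have $G_i=\tilde Z_i'B'\tilde Z_i$. For a unit vector $a$, the pair $(\tilde Z_ia,\varepsilon_i)$ is gaussian with covariance within $\delta$ of $I_{2T}$. Hence
\[
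a'\Gamma a=\tau+O(\delta),\qquad a'\Omega a=\|W_RR^{1/2}\|_F^2+O(\delta).
\]
Let $\Lambda_j=\cov(\tilde Z_ia,\tilde Z_ie_j)$, so that $\sum_j\|\Lambda_j\|_F^2\leq C$. By the formula for gaussian fourth moments,
\[
\E\|G_i'a\|^2=\sum_{j=1}^p\E\big[(\tilde Z_ie_j)'B\tilde Z_ia\big]^2\leq\sum_{j=1}^p\big[(1+\delta)^2\tau+C\|\Lambda_j\|_F^2\big]\leq(1+\delta)^2p\tau+C .
\]
The same holds for $\E\|G_ia\|^2$. We may thus take $\lambda=\tau-C\delta$, and then $\limsup d/N\leq\kappa/\tau+O(\delta)$. This proves (a).

Now let $R=I_T$, so that $\|\Omega\|=\tau+O(\delta)$. Keep the tuning constants fixed as $\delta$ decreases, so that (\ref{tail}) holds uniformly. By (\ref{id}), the identity permutation contributes at most $\tau^{-1}(\kappa/\tau)^{k-1}+O(\delta)+o(1)$ to $N\E S_k^2$, for each fixed $k$.

The reversal, for $k\geq2$, is a single strip whose two capped end tensors have the form $\E[X_i'a\,\xi_i']$. By the gaussian fourth moment formula, this matrix is a fixed linear combination of the matrices
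\[
\E[a'z_{i,s}\varepsilon_{i,t'}]\,\E[z_{i,t}z_{i,s'}']\qquad\text{and}\qquad \E[z_{i,t}\varepsilon_{i,t'}]\,\E[(a'z_{i,s})z_{i,s'}'] .
\]
Its Frobenius norm is therefore at most $C\delta\sqrt p$. As in Lemma \ref{L3}, the value of the reversal is at most $C\delta^2p\,\sigma^{2(k-2)}$ in absolute value, and it contributes $O(\delta^2)$ to $N\E S_k^2$. Summing over $k$ and letting $\delta\to0$ gives the upper bound $\sum_k\tau^{-1}(\kappa/\tau)^{k-1}=1/(\tau-\kappa)$.

\subsubsection*{The lower bounds}

Let $\mathsf P$ be the orthogonal projection on the space $\mathcal WR^{1/2}$. For an integer $n\geq1$ put
\[
\mathcal J_n=\|\mathsf PR^{1/2}\|_F^2\Big/\sum_{k=0}^n(\kappa/\tau)^k .
\]
Let $\mathcal L(x)$ be a bounded, continuous, nonnegative and nondecreasing function of $|x|$, and let $\mathcal N\sim N(0,1)$. We shall prove that
\begin{equation}\label{LAM}
\liminf_{N\to\infty}\ \inf_{\hat\alpha_1}\ \sup_{\mathcal G_N(R,\delta)}\E\mathcal L\big(\sqrt N(\hat\alpha_1-\alpha_1)\big)\geq\E\mathcal L\big(\mathcal N/\sqrt{\mathcal J_n}\big).
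\end{equation}
If $\kappa\geq\tau$, then $\mathcal J_n\to0$ as $n\to\infty$. Part (b) follows on choosing $\mathcal L\leq1\{|\cdot|>x\}$ with $\mathcal L(\infty)=1$. If $R=I_T$ and $\kappa<\tau$, then $\mathcal J_n\to\tau-\kappa$, and truncated quadratic losses give the lower bound in (c).

The idea is to draw the covariance matrix of the regressors at random, and to move $\alpha$ in a direction that is a polynomial in this matrix. The polynomial is chosen so that the effect on the outcomes nearly cancels once we average over the part of the matrix that the sample does not reveal.

\medskip\noindent\emph{Step 1: a random covariance matrix.}
Fix a small $\omega\in(0,\kappa)$ with $3\sqrt{T\omega}\leq\delta/2$, and let $\nu=\lceil p/\omega\rceil$. Let $\Xi$ be a $\nu\times Tp$ matrix of independent $N(0,1)$ variables, and set $\Sigma=\Xi'\Xi/\nu$, with $p\times p$ blocks $\Sigma_{st}$. By the standard bounds on the singular values of a gaussian matrix, the event
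\[
\mathcal E=\{\|\Sigma-I\|\leq3\sqrt{T\omega}\}
\]
has probability tending to one.

Let $\mathcal F$ be the space of linear combinations of \emph{words} $A_1\otimes\dots\otimes A_k$ in $T\times T$ matrices, including the empty word $\varnothing$. For $x>0$, let $\langle\cdot,\cdot\rangle_x$ be the inner product under which words of different lengths are orthogonal and
\[
\langle A_1\otimes\dots\otimes A_k,\ \check A_1\otimes\dots\otimes\check A_k\rangle_x=x^{-k}\prod_{l=1}^k\tr(A_l'\check A_l).
\]
Write $\|\cdot\|_x$ for its norm. Define operators on $\mathcal F$ by $\mathsf a(A)\varnothing=0$, $\mathsf g(A)\varnothing=A$ and
\[
\mathsf a(A)(A_1\otimes w)=\tr(AA_1)w,\qquad \mathsf g(A)(A_1\otimes w)=A\otimes A_1\otimes w+(AA_1)\otimes w .
\]
Define a linear map $\Psi:\mathcal F\to\R^p$ by $\Psi(\varnothing)=e_1$ and
\begin{equation}\label{Psi}
\Big(\sum_{s,t}A_{st}\Sigma_{st}\Big)\Psi(w)=\Psi\big(\{\tr A+\mathsf a(A)+\omega\mathsf g(A)\}w\big).
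\end{equation}
This determines $\Psi(A\otimes w)$ from shorter words. Each $\Psi(w)$ is thus a fixed polynomial in the blocks of $\Sigma$, applied to $e_1$.

Split $\Xi$ into its first $N$ rows $\Xi_1$ and the rest $\Xi_2$, and put $\hat\Sigma=\Xi_1'\Xi_1/N$. Let $\check\Psi$ be defined like $\Psi$, with $\Xi_2$ replaced by an independent copy $\Xi_3$. We claim that, in probability,
\begin{align}
\Psi(w)'\Psi(\check w)&\to\langle w,\check w\rangle_\omega,\label{lim1}\\
\Psi(w)'\Big(\sum_{s,t}A_{st}\hat\Sigma_{st}\Big)\check\Psi(\check w)&\to\big\langle w,\{\tr A+\mathsf a(A)+\kappa\mathsf g(A)\}\check w\big\rangle_\kappa .\label{lim2}
\end{align}
Apply Proposition \ref{P1} in Appendix B with $c_1=1/\kappa$ and $c_2=c_3=1/\omega-1/\kappa$. In its notation, $\sum A_{st}\Sigma_{st}$ corresponds to $\omega\mathsf p(A,A,0)$ and $\sum A_{st}\hat\Sigma_{st}$ corresponds to $\kappa\mathsf p(A,0,0)$. Induction in (\ref{Psi}) shows that $\Psi(w)$ corresponds to the word $w$ with each letter $A$ replaced by $(A,A,0)$. This gives (\ref{lim1}). Likewise, $\check\Psi$ replaces $A$ by $(A,0,A)$. In (\ref{lim2}), therefore, the letters on one side of the inner product have zero third component and those on the other have zero second component. Only first components contribute, and this gives (\ref{lim2}).

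For $w=(w_1,\dots,w_T)\in\mathcal F^T$ put $(\mathsf aw)_s=\sum_t\mathsf a(e_se_t')w_t$. Then (\ref{lim2}) implies
\begin{equation}\label{square}
\sum_{s,t}\Psi(w_s)'\hat\Sigma_{st}\check\Psi(w_t)\xrightarrow{p}\sum_s\|w_s+(\mathsf aw)_s\|_\kappa^2 .
\end{equation}
Indeed, the terms $\tr A$ and $\mathsf a(A)$ give $\sum_s\|w_s\|_\kappa^2+\sum_s\langle w_s,(\mathsf aw)_s\rangle_\kappa$. The map $w\mapsto\kappa A\otimes w$ is adjoint to $\mathsf a(A')$, so it gives the second cross term. Finally,
\[
\kappa\langle A_1\otimes w,(e_se_t'A_2)\otimes\check w\rangle_\kappa=\sum_l(A_1)_{sl}(A_2)_{tl}\langle w,\check w\rangle_\kappa
\]
and $\mathsf a(e_le_s')(A_1\otimes w)=(A_1)_{sl}w$. Hence the remaining part of $\mathsf g$ gives $\sum_l\|(\mathsf aw)_l\|_\kappa^2$.

\medskip\noindent\emph{Step 2: the alternatives.}
Define $\chi_0,\dots,\chi_{n+1}$ by $\chi_{n+1}=0$ and
\[
\chi_k+\chi_{k+1}=(-\kappa/\tau)^k\Big/\sum_{l=0}^n(\kappa/\tau)^l,\qquad k=0,\dots,n .
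\]
The alternating sum of these equations gives $\chi_0=1$. Set $u=\Psi(\sum_{k\leq n}\chi_kB^{\otimes k})$. By (\ref{lim1}), $u_1\to1$ in probability, and $\|u\|\leq C_n\omega^{-n/2}$ with probability tending to one. Here and below $C_n$ does not depend on $\omega$.

Define $T\times T$ arrays with entries in $\R^p$ by
\[
v_{ts}=\sum_l(R^{1/2})_{tl}\Sigma_{sl}u,\qquad m=\mathsf Pv,\qquad f=m-v,
\]
where $\mathsf P$ acts on the indices $(t,s)$. On $\mathcal E$, these arrays and $u$ are bounded by a constant that depends on $n$ and $\omega$. For $h\in\R$, let $\alpha=hu/\sqrt N$, and let $(\tilde z_i,\eta_i,\varepsilon_i)$ be centred gaussian with $\cov(\tilde z_i)=\Sigma$, $(\eta_i,\varepsilon_i')'\sim N(0,I_{T+1})$ and
\[
\E\tilde z_{i,s}\eta_i=hf_{Ts}/\sqrt N,\qquad \E\tilde z_{i,s}\varepsilon_{i,t}=h(f_{ts}-f_{Ts})/\sqrt N .
\]
Since $f$ is orthogonal to $\mathcal WR^{1/2}$, the array $fR^{1/2}$ is orthogonal to $\mathcal W$. This means that $(fR^{1/2})_{ts}=(fR^{1/2})_{Ts}$ for $t\geq s$. Therefore $\E z_{i,s}\varepsilon_{i,t}=0$ for $s\leq t$. For any fixed $\bar h$, on $\mathcal E$ and for large $N$, these laws exist and belong to $\mathcal G_N(R,\delta)$ for all $|h|\leq\bar h$. Off $\mathcal E$ use any law in the class. Averaging over $\Xi$ gives one mixture for each $h$, and under it $\sqrt N\alpha_1\to h$ in probability.

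Let $m_t\in\R^{Tp}$ stack $m_{t1},\dots,m_{tT}$. By construction $\E\tilde z_iy_{i,t}=hm_t/\sqrt N$. Given $\Sigma$ and $\tilde z_i$, the vector $y_i$ is therefore gaussian with means $h\tilde z_i'\Sigma^{-1}m_t/\sqrt N$ and covariance $I_T+\iota\iota'+O(1/N)$.

\medskip\noindent\emph{Step 3: simplifying the experiment.}
Dropping the $O(1/N)$ term changes the law of the sample by $O(1/N)$ in Kullback--Leibler divergence. Next replace $\Sigma^{-1}m_t$ by
\[
\phi_t=\sum_{k=0}^n(I-\Sigma)^km_t .
\]
With probability tending to one, the difference has norm at most $C_n\omega^{(n+1)/2}\|u\|\leq C_n\sqrt\omega$. Also, the $N\times Tp$ matrix $\tilde Z$ with rows $\tilde z_i'$ has norm at most $C\sqrt N$ with probability tending to one. For $|h|\leq\bar h$, the two changes thus cost at most $C_n\bar h\sqrt\omega+o(1)$ in total variation.

We may generate $\tilde Z$ as $O\Xi$, where $O$ is an independent $N\times\nu$ matrix of independent $N(0,1/\nu)$ variables. Multiply $\Xi$ on the left by an orthogonal matrix, depending only on $O$, whose first $N$ rows are $(OO')^{-1/2}O$. This changes neither $\Sigma$ nor the joint law of $(O,\Xi)$. We may therefore assume that $\tilde Z=(OO')^{1/2}\Xi_1$. With probability tending to one, $\|O\|\leq L:=1+2\sqrt{\omega/\kappa}$.

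Let $\mu\in\R^{NT}$ stack the vectors $\mu_t=1_{\mathcal E}\,\Xi_1\phi_t/\sqrt N$. On $\mathcal E$, the period $t$ outcomes now have conditional mean $h(OO')^{1/2}\mu_t$. Up to an event of vanishing probability, the data can then be simulated, without knowing $h$, from
\begin{equation}\label{red}
\Xi_1\quad\text{and}\quad y^\circ=hL\mu+N(0,I_{NT}).
\end{equation}
To do so, draw $O$, multiply each of the $T$ blocks of $y^\circ$ by $(OO')^{1/2}/L$, and add independent gaussian noise to restore the covariance.

\medskip\noindent\emph{Step 4: the information in (\ref{red}).}
By (\ref{Psi}), the vector $m_{ts}$ and the $s$th block of $\phi_t$ are the images under $\Psi$ of elements $\mathsf m_{ts}(\omega)$ and $\mathsf f_{ts}(\omega)$ of $\mathcal F$. These elements are polynomials in $\omega$ and do not depend on $N$. Let $\check\mu$ be defined like $\mu$, with $\Xi_3$ in place of $\Xi_2$. Then (\ref{square}) gives
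\begin{equation}\label{overlap}
\mu'\check\mu\xrightarrow{p}\mathcal J(\omega):=\sum_{t,s}\big\|\mathsf f_{ts}(\omega)+(\mathsf a\mathsf f_t(\omega))_s\big\|_\kappa^2 ,
\end{equation}
which is a polynomial in $\omega$.

We evaluate it at zero. At $\omega=0$, multiplication by $\Sigma-I$ corresponds to $\mathsf a$, so $\mathsf f_t(0)=\sum_{k\leq n}(-\mathsf a)^k\mathsf m_t(0)$. The words in $\mathsf m_t(0)$ have length at most $n$, and $\mathsf a$ shortens words. Hence $\mathsf f_t(0)+\mathsf a\mathsf f_t(0)=\mathsf m_t(0)$. Since $\mathsf a(e_se_l')B^{\otimes(k+1)}=B_{ls}B^{\otimes k}$,
\[
\mathsf m_{ts}(0)=\sum_{k=0}^n\big[\mathsf P\{R^{1/2}(\chi_kI_T+\chi_{k+1}B)\}\big]_{ts}B^{\otimes k}=(\mathsf PR^{1/2})_{ts}\sum_{k=0}^n(\chi_k+\chi_{k+1})B^{\otimes k}.
\]
The last equality holds because $I_T-B$ is orthogonal to $R^{1/2}\mathcal WR^{1/2}$, so that $\mathsf P(R^{1/2}B)=\mathsf PR^{1/2}$. As $\|B^{\otimes k}\|_\kappa^2=(\tau/\kappa)^k$, we obtain
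\[
\mathcal J(0)=\|\mathsf PR^{1/2}\|_F^2\sum_{k=0}^n(\chi_k+\chi_{k+1})^2(\tau/\kappa)^k=\mathcal J_n .
\]

\medskip\noindent\emph{Step 5: conclusion.}
Since $\|\Xi_1\|^2\leq\nu\|\Sigma\|$, the norms of $\mu$ and $\check\mu$ are bounded uniformly in $N$. Given $\Xi_1$, these vectors are i.i.d.\ with mean $\bar\mu=\E[\mu\mid\Xi_1]$. Taking conditional expectations in (\ref{overlap}) shows that $\mu'\bar\mu$, $\check\mu'\bar\mu$ and $\|\bar\mu\|^2$ also converge to $\mathcal J(\omega)$ in probability. The $\chi^2$ divergence of the law of (\ref{red}) from the same law with $\bar\mu$ in place of $\mu$ is
\[
\E\exp\big\{h^2L^2(\mu-\bar\mu)'(\check\mu-\bar\mu)\big\}-1 .
\]
It tends to zero, uniformly in $|h|\leq\bar h$, by bounded convergence.

After this replacement, the experiment given $\Xi_1$ is a gaussian shift with information $L^2\|\bar\mu\|^2$. Under the prior $h\sim N(0,\varsigma^2)$, the posterior is gaussian with precision $\varsigma^{-2}+L^2\|\bar\mu\|^2$, and its mean minimizes the expected loss. Since $\mathcal L$ is bounded and uniformly continuous, the left side of (\ref{LAM}) is at least
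\[
\E\mathcal L\Big(\frac{\mathcal N}{\sqrt{\varsigma^{-2}+L^2\mathcal J(\omega)}}\Big)-\sup\mathcal L\cdot\big\{C_n\bar h\sqrt\omega+\PP(\varsigma|\mathcal N|>\bar h)\big\}.
\]
Let $\omega\to0$, then $\bar h\to\infty$, and then $\varsigma\to\infty$. This proves (\ref{LAM}). \qed

\section{Appendix B}

For $j=1,2,3$ and $l=1,\dots,\nu_j$, let $\Xi_{j,l}$ be independent $T\times p$ matrices of independent $N(0,1)$ variables, where $\nu_j/p\to c_j\in(0,\infty)$. In Appendix A they are the rows of $\Xi_j$, reshaped. For a triple $x=(A_1,A_2,A_3)$ of $T\times T$ matrices put
\[
\Pi(x)=\frac1p\sum_{j=1}^3\sum_{l=1}^{\nu_j}\Xi_{j,l}'A_j\Xi_{j,l},\qquad \psi(x)=\sum_{j=1}^3c_j\tr A_j .
\]
Triples are multiplied and transposed componentwise. Consider linear combinations of words in triples. Let words of different lengths be orthogonal, and let
\[
\langle x_1\otimes\dots\otimes x_k,\ \check x_1\otimes\dots\otimes\check x_k\rangle=\prod_{l=1}^k\psi(x_l'\check x_l).
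\]
Define $\mathsf p(x)\varnothing=\psi(x)\varnothing+x$ and
\[
\mathsf p(x)(x_1\otimes w)=\psi(x)\,x_1\otimes w+\psi(xx_1)\,w+x\otimes x_1\otimes w+(xx_1)\otimes w .
\]
Note that $\Pi(x)'=\Pi(x')$ and that $\mathsf p(x')$ is adjoint to $\mathsf p(x)$.

\begin{proposition}\label{P1}
For fixed triples $x_1,\dots,x_k$, as $p\to\infty$,
\[
e_1'\Pi(x_1)\cdots\Pi(x_k)e_1\xrightarrow{p}\langle\varnothing,\mathsf p(x_1)\cdots\mathsf p(x_k)\varnothing\rangle .
\]
\end{proposition}

\begin{proof}
Let $Q=\Pi(x_1)\cdots\Pi(x_k)$. The $\Pi(x)$ are real compound Wishart matrices. By their genus expansion \citep{Red}, $p^{-1}\tr Q$ converges in probability to
\[
\sum_\pi\ \prod_{\{l_1<\dots<l_s\}\in\pi}\psi(x_{l_1}\cdots x_{l_s}),
\]
where the sum is over the noncrossing partitions of $\{1,\dots,k\}$. This sum equals the right side of the claim by the Fock space representation of free Poisson variables; see \cite{GSS} and \cite{MSp}.

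The law of $Q$ is invariant under orthogonal conjugation. We may therefore replace $e_1$ by an independent vector $a$ that is uniform on the unit sphere. Given $Q$, the variable $a'Qa$ has mean $p^{-1}\tr Q$ and variance at most $2\|Q\|^2/p$. Since $\|Q\|=O_p(1)$, the claim follows.
\end{proof}

\end{document}
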